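# Donaldson–Floer theory extends to surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend instanton Floer homology with complex coefficients down to surfaces. A closed connected surface with a non-trivial $SO(3)$-bundle is sent to a finite-dimensional, homologically smooth $A_\infty$-algebra. A cobordism is sent to a bimodule, and gluing becomes tensor product. The Ext groups between these bimodules are instanton homology groups. We deduce a Hochschild cohomology formula for the instanton homology of every non-trivial admissible bundle, and a pairing theorem for framed instanton homology along surfaces of any genus.

## 1. Introduction

Cazassus [C] develops chain-level Morse theory as a model for a conjectural extended field theory containing instanton homology and the Donaldson polynomials. In dimensions 2, 3 and 4, this theory should send a surface to an $A_\infty$-category and a cobordism to a functor, so that instanton homology is recovered by gluing [C, §8]. The problem goes back to Donaldson and Fukaya, and is usually approached through moduli spaces of flat connections. We construct such a theory for connected surfaces within gauge theory, and show that it is of finite type.

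**Definition 1.1.** All manifolds are compact, oriented, and carry an $SO(3)$-bundle.

- A *surface* is closed, connected and of positive genus, and its bundle is non-trivial.
- A *cobordism* $Y\colon\Sigma\to\Sigma'$ is a connected 3-manifold with an identification $\partial Y\cong-\Sigma\sqcup\Sigma'$, bundles included.

We write $YY'$ for $Y$ followed by $Y'$, $1_\Sigma$ for the product cobordism, and $Y^t\colon\Sigma'\to\Sigma$ for $Y$ with the opposite orientation. For $Y\colon\Sigma\to\Sigma$, let $[Y]$ be the closed manifold obtained by identifying the two ends.

The instanton homology $I([Y])$ is always defined, and we take it over $\mathbb C$. The groups $I([YZ^t])$ are the morphism spaces from $Z$ to $Y$ in Donaldson's category of cobordisms $\Sigma\to\Sigma'$. Everything below is $\mathbb Z/2$-graded, tensor products are derived, and isomorphisms and exact triangles are understood up to shifts of their terms.

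**Theorem A.** *One can assign to every surface $\Sigma$ a finite-dimensional $A_\infty$-algebra $A(\Sigma)$, and to every cobordism $Y\colon\Sigma\to\Sigma'$ a finite-dimensional $(A(\Sigma'),A(\Sigma))$-bimodule $M(Y)$, with the following properties.*

1. *$M(1_\Sigma)\simeq A(\Sigma)$ and $M(YY')\simeq M(Y')\otimes_{A(\Sigma')}M(Y)$.*
2. *For all $Y,Z\colon\Sigma\to\Sigma'$ there are isomorphisms, compatible with composition,*
$$I([YZ^t])\cong \operatorname{Ext}^*(M(Z),M(Y)).$$
3. *$A(\Sigma)$ is homologically smooth.*
4. *There are finite splittings $A=\prod_\lambda A_\lambda$ and $M=\bigoplus_\lambda M_\lambda$, indexed by the eigenvalues of $(\mu(\Sigma),\mu(\mathrm{pt}))$. For each $\lambda$, the bimodules $M_\lambda(Y)$ split-generate the category of perfect $(A_\lambda(\Sigma'),A_\lambda(\Sigma))$-bimodules.*

Item 2 contains the four-dimensional part of the theory. A 4-dimensional cobordism with corners from $Z$ to $Y$ has boundary $[YZ^t]$. Its relative Donaldson invariants are therefore bimodule morphisms $M(Z)\to M(Y)$, and stacking cobordisms composes them, up to sign.

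Call a closed connected 3-manifold *admissible* if its bundle is non-trivial on some closed oriented surface. Every such manifold has the form $[Y]$.

**Corollary A.** *For $Y\colon\Sigma\to\Sigma$ one has $I([Y])\cong HH^*(A(\Sigma),M(Y))$. The ring $HH^*(A(\Sigma))$ is $I(\Sigma\times S^1)$ with its pair-of-pants product.*

Framed instanton homology $I^\#$ lets us treat manifolds with trivial bundle as well.

**Corollary B.** *Let $F$ be a closed connected oriented 2-manifold. There is a finite-dimensional, homologically smooth $A_\infty$-algebra $A^\#(F)$, and a finite-dimensional module $M^\#(N)$ for each connected 3-manifold $N$ with boundary $F$, such that*
$$I^\#(-N_0\cup_F N_1;\mathbb C)\cong\operatorname{Ext}^*_{A^\#(F)}\big(M^\#(N_0),M^\#(N_1)\big).$$

The finiteness also has consequences that involve no $A_\infty$-structure.

**Corollary C.** *Given $\Sigma$ and $\Sigma'$, there are finitely many cobordisms $Z_1,\dots,Z_m\colon\Sigma'\to\Sigma$ and a constant $c$ with the following properties, for all $Y,Y'\colon\Sigma\to\Sigma'$.*

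1. *If a cobordism with corners from $Y$ to $Y'$ induces isomorphisms $I([YZ_i])\to I([Y'Z_i])$ for all $i$, then it induces an isomorphism $I([YZ])\to I([Y'Z])$ for every $Z$.*
2. *With $r(Y)=\sum_i\dim I([YZ_i])$, one has $\dim I([Y'Y^t])\le c\,r(Y)\,r(Y')$.*

We do not treat disconnected surfaces, or the further extension to circles proposed in [C]; see Section 8.

### 1.1. Related work

Fukaya [F1, F2] states gluing theorems for instanton homology in terms of Fukaya categories of flat connections, and outlines their proofs; see also [DF]. Daemi, Fukaya and Lipyanskiy [DFL] prove an Atiyah–Floer isomorphism for admissible splittings with embedded Lagrangians. Wehrheim and Woodward [WW] construct the symplectic counterpart of the theory in dimensions 2 and 3. Ye [Y] makes the instanton complex of closed 3-manifolds into a symmetric monoidal $\infty$-functor, and discusses an extension to surfaces as an expectation. Sutured instanton homology has recently been compared with Heegaard Floer homology [X]. We do not use that comparison.

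The shape of Theorem A comes from bordered Heegaard Floer homology [LOT1, LOT2]. In monopole Floer homology, Baldwin and Bloom [BB] proposed an $A_\infty$-category of bordered 3-manifolds. They and Culler [Cu] showed that bordered 3-manifolds are finitely generated under surgery triangles, which anticipates the pairing formula of Corollary B.

Items 2–4 of Theorem A need more, namely a finite resolution of the identity cobordism. To obtain it we adapt Seidel's method of generation by relations among Dehn twists [Se, §5], used in genus two by Smith [Sm]. We combine it with results of Muñoz [Mu] and Kronheimer–Mrowka [KM1]. The use of a resolution of the diagonal follows Abouzaid and Smith [AS]. Encoding composition by a representable multicategory is an idea of Hermida [H].

### 1.2. Organization of the paper

Section 2 lists the results we quote, and Section 3 outlines the argument. Section 4 constructs families of 4-manifolds indexed by trees, and Section 5 derives the algebraic structure they carry. Section 6 resolves the identity cobordism. Section 7 proves Theorem A and the corollaries. Section 8 returns to the programme of [C].

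## 2. Some background

### 2.1. Instanton homology

For admissible $N$, let $CI(N)$ be Floer's complex over $\mathbb C$, defined using gauge transformations that lift to $SU(2)$. It is finite-dimensional and relatively $\mathbb Z/8$-graded. A reference connection fixes its signs and an absolute $\mathbb Z/2$-grading. We use five known results.

**(I1) Families of metrics** [KM2, §§3.9, 5.1], [Sc, §4]; see also [Y]. Let $W$ be a connected cobordism from $N_1\sqcup\dots\sqcup N_r$ to $N$, with $r\geq0$ and all ends admissible. Let $o(W)$ be the graded orientation line of the anti-self-duality operator between the reference connections. These lines have associative gluing isomorphisms.

Let $G$ be a compact oriented manifold with corners parametrizing metrics and regular perturbations on $W$. Over $\partial G$, the metrics may be broken along separating admissible hypersurfaces. Counting instantons gives a map of parity $\dim G$,
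$$m_G\colon o(W)\otimes CI(N_1)\otimes\dots\otimes CI(N_r)\to CI(N),\qquad [\partial,m_G]=m_{\partial G}.$$
If a face is the product of families on the two sides of a break, its map is the composite of their maps. Regular perturbations given over $\partial G$ extend over $G$. When $G$ is a point, the induced map $I(W)$ on homology is independent of the choices.

**(I2) The $\mu$-operators** [D], [KM1, §7]. Homology classes $x$ of $N$ act on $I(N)$ by graded-commuting operators $\mu(x)$, of degree $4-\dim x$ up to a sign convention. If $x$ lies in an incoming end and is homologous in $W$ to a class $x'$ of $N$, then $I(W)$ intertwines $\mu(x)$ and $\mu(x')$, with Koszul signs.

**(I3) The spectrum** [Mu], [KM1, Prop. 7.1, Cor. 7.2]. Put
$$\Lambda_g=\{(2j\,i^r,\ 2(-1)^r): 0\le j\le g-1,\ 0\le r\le3\}.$$
If $N$ contains a surface $\Sigma$ of genus $g$, the simultaneous eigenvalues of $(\mu(\Sigma),\mu(\mathrm{pt}))$ on $I(N)$ lie in $\Lambda_g$. Write $I(N)_\lambda$ for the generalized eigenspaces. For the product bundle and every $\lambda\in\Lambda_g$, the space $I(\Sigma\times S^1)_\lambda$ is non-zero. It is a cyclic module over the algebra generated by $\mu(H_*(\Sigma))$.

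To read off the last assertion from [Mu], recall that $I(\Sigma\times S^1)$ is the sum of the two eigenspaces of an involution of degree 4. One of them is Muñoz's ring, which is generated by $\mu$-classes and carries $2g-1$ of the $4g-2$ eigenvalues. Let $\rho$ be multiplication by $e^{2\pi i d/8}$ in degree $d$. It exchanges the two eigenspaces and rescales the $\mu$-operators. So the second eigenspace is also cyclic, and carries the other $2g-1$ eigenvalues.

For $\lambda\in\bigcup_g\Lambda_g$, let $k(\lambda)$ be the least $g$ with $\lambda\in\Lambda_g$.

**(I4) Excision** [KM1, Thm. 7.7]. Let $S$ be a surface of genus $k(\lambda)$, and let $Y,Y'\colon S\to S$. Glue $[0,1]\times Y$ and $[0,1]\times Y'$ to (octagon)$\,\times S$ along alternate sides of the octagon, to form the excision cobordism from $[Y]\sqcup[Y']$ to $[YY']$. It induces an isomorphism
$$I([Y])_\lambda\otimes I([Y'])_\lambda\to I([YY'])_\lambda .$$
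The reference treats $\lambda=(2k-2,2)$. The other cases follow by applying $\rho$, since cobordism maps are homogeneous.

**(I5) The surgery triangle** [Sc, §§2, 3, 5]. Let $N_0,N_1,N_2$ be the $\infty$, $-1$ and $0$ surgeries on a framed knot, and let $\omega$ be a curve in its complement. Give $N_0$ and $N_1$ the bundles with $w_2$ dual to $\omega$. Give $N_2$ the bundle dual to $\omega$ plus the surgery core. Assume all three are admissible.

There are 2-handle cobordisms $X_{01}$ and $X_{12}$, which are products away from the knot, with chain maps $f_0$ and $f_1$. Their composite $X_{02}$ contains a 3-sphere bounding a punctured $\overline{\mathbb{CP}}{}^2$, called $U$, on which the bundle is non-trivial. Take a path of metrics on $X_{02}$, broken along $N_1$ at one end and along $\partial U$ at the other. It gives a null-homotopy $h$ of $f_1f_0$, and
$$(f_0,h)\colon CI(N_0)\to\operatorname{Cone}(f_1)$$
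is a quasi-isomorphism.

### 2.2. $A_\infty$-categories

We follow [Se, Part I], and [Ma] for modules over several categories. Categories and modules are cohomologically unital. The split-closed derived category of $\mathcal A$ is the thick subcategory generated by the modules $\hom(-,Y)$. We write $\langle X_i\rangle$ for the thick subcategory generated by objects $X_i$.

We use three forms of the Yoneda lemma.

- Morphisms $\hom(-,Y)\to\mathcal M$ correspond to classes in $H^*\mathcal M(Y)$.
- Morphisms from the *free bimodule* $\hom(-,Y)\otimes\hom(Z,-)$ to a bimodule $\mathcal M$ correspond to classes in $H^*\mathcal M(Y,Z)$.
- Tensoring with a cocycle representing the identity gives $\mathcal N(Y)\simeq\mathcal N\otimes_{\mathcal A}\hom(-,Y)$.

A bimodule is *perfect* if it lies in the thick subcategory generated by the free ones. A category or algebra is *homologically smooth* if its diagonal bimodule is perfect. Restriction to the endomorphism algebra of a split-generator is an equivalence on derived categories of modules and of bimodules. It preserves tensor products and perfect objects.

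### 2.3. Operahedra

Our trees are planar and rooted, and each vertex has at least one edge above it. A *nest* in a tree $t$ is a connected proper set of at least two vertices. We regard a nest $n$ as a tree, and write $t/n$ for the result of contracting it.

If $t$ has $v\ge2$ vertices, its *operahedron* $K_t$ is a polytope of dimension $v-2$. Its faces correspond to sets of nests that are pairwise disjoint or nested. The facet of $n$ is $K_{t/n}\times K_n$. For a linear tree, $K_t$ is an associahedron. The cellular chains of the operahedra govern non-symmetric homotopy operads, and we take orientations and signs from [LA].

## 3. Informal outline

The cobordisms $\Sigma\to\Sigma'$ form an $A_\infty$-category whose morphism complexes are $CI([YZ^t])$. To describe concatenation, we also consider the complexes $CI([Y_1\cdots Y_nZ^t])$, thought of as morphisms from $Z$ to the string $(Y_1,\dots,Y_n)$. These compose along trees. Since the faces of operahedra are products, the fibre products that lead to forests in [C] do not arise.

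Fix an eigenvalue $\lambda$ and a surface $S$ of genus $k(\lambda)$. By excision, $S$ behaves on the $\lambda$-part as the empty surface should. So we attach to $\Sigma$ the category of cobordisms $S\to\Sigma$.

The main step shows that $1_\Sigma$ is built from finitely many cobordisms factoring through $S$. By the surgery triangle, a Dehn twist differs from $1_\Sigma$ by a cobordism factoring through smaller genus. A positive relation among Dehn twists therefore gives an endomorphism $z$ of $1_\Sigma$ whose cone is built from such cobordisms. The endomorphism ring is local, so $z$ is invertible or nilpotent. We exclude the first case when the genus exceeds $k(\lambda)$. Then $1_\Sigma$ is a summand of the cone of a power of $z$, and we induct on the genus.

## 4. Tautological families of 4-manifolds

### 4.1. Quilts

**Definition 4.1.** A *quilt* $Q$ is a sphere with holes, with one outgoing boundary circle and the others incoming. It carries disjoint, cooriented, properly embedded arcs, called *seams*, which cut it into discs, called *patches*. Each patch is labelled by a surface. Each seam is labelled by a cobordism between the labels of its two sides.

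Let $W(Q)$ be the 4-manifold glued from the pieces (patch)$\,\times\Sigma$ and (seam)$\,\times Y$, with the pulled-back bundles. A circle in $Q$ crossing seams $Y_1,\dots,Y_r$ in order has preimage $[Y_1\cdots Y_r]$, where a seam crossed backwards contributes its transpose. This hypersurface is connected, separating and admissible. So (I1) applies to $W(Q)$ and to its decompositions along such circles.

The manifold $W(Q)$ does not change if a seam labelled $YY'$ is replaced by two parallel seams, or if a seam labelled $1_\Sigma$ is erased. Call $Q$ a *cylinder* if, after such moves, it is an annulus whose seams all join the two boundary circles. Then $W(Q)$ is a product, so it induces an isomorphism.

Fix metrics on all surfaces and cobordisms, of product form near boundaries. A metric on $Q$ is *adapted* if it is a product near the seams and near the boundary, with consecutive seam ends at distance 1 along each boundary circle. It induces a metric on $W(Q)$, to which we attach cylindrical ends.

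The space of adapted metrics is weakly contractible. Since the patches are discs, so is the group of diffeomorphisms of $Q$ that preserve the seams and fix a neighbourhood of the boundary. This group acts freely on the metrics. Hence:

$(*)$ *The moduli space of adapted quilts isomorphic to $Q$ is weakly contractible.*

In particular, the line $o(Q)=o(W(Q))$ is canonically determined by the isomorphism class of $Q$.

### 4.2. Families over the operahedra

A *type* is a tuple $\tau=(Z;Y_1,\dots,Y_n)$ with $n\geq1$, in which the $Y_i$ are composable and $Z$ has the same source and target as $Y_1\cdots Y_n$. Put $N_\tau=[Y_1\cdots Y_nZ^t]$, and choose data defining $CI(N_\tau)$.

A *labelled tree* has its edges labelled by cobordisms so that each vertex $v$ has a type $\tau(v)$, with $Z$ below and the $Y_i$ above. The root and leaf labels then form a type $\tau(t)$.

Draw $t$ in a disc with its external edges ending on the boundary, and remove a small disc around each vertex. This is a quilt $Q_t$, and $W(Q_t)$ is a cobordism from $\bigsqcup_vN_{\tau(v)}$ to $N_{\tau(t)}$. A circle $c_n$ closely surrounding a nest $n$ cuts $Q_t$ into $Q_n$ and $Q_{t/n}$.

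**Lemma 4.2.** *There are families of metrics and regular perturbations on the manifolds $W(Q_t)$, parametrized by the $K_t$, with the following property. Over the facet of $n$, the family is broken along $c_n$ and is the product of the families for $t/n$ and $n$.*

*Proof.* We induct on the number of vertices. The condition defines a family of broken adapted quilts on each facet of $K_t$. By induction these agree where facets meet. Replacing the breaks by long necks extends the family over a collar of $\partial K_t$. The inner boundary of the collar is a sphere of unbroken quilts, which can be filled by $(*)$. The perturbations prescribed over $\partial K_t$ are regular, being products of regular ones. They extend by (I1). ∎

### 4.3. Orientations

**Lemma 4.3.** *There are graded lines $\ell(\tau)$ and isomorphisms*
$$\theta_t\colon\bigotimes_v\ell(\tau(v))\to\ell(\tau(t))\otimes o(Q_t)$$
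*such that, for every nest $n$, $\theta_t$ is the composite of $\theta_n$, $\theta_{t/n}$ and the gluing map $o(Q_{t/n})\otimes o(Q_n)\to o(Q_t)$.*

*Proof.* Fix a surface $\Sigma_0$ and cobordisms $B_\Sigma\colon\Sigma_0\to\Sigma$. We define a quilt $Q_t^+$. Draw $t$ in one hemisphere of a sphere, and label the other hemisphere by $\Sigma_0$. The ends of $t$ divide the equator into arcs, which become seams labelled by the $B_\Sigma$. Remove discs around the vertices and around the ends of $t$, and declare the root end outgoing. Choose reference connections on the new closed 3-manifolds. Set $\ell(\tau)=o(Q_\tau^+)$, regarding $\tau$ as a tree with one vertex.

For an internal edge $e$, let $d_e$ be a circle crossing $e$ and two equatorial arcs, and enclosing the part of $t$ above $e$. These circles can be chosen disjoint. Together they cut $Q_t^+$ into the quilts $Q_{\tau(v)}^+$. On the other hand, the circle $c_t$ around all the vertices of $t$ cuts $Q_t^+$ into $Q^+_{\tau(t)}$ and $Q_t$.

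For a system $E$ of disjoint circles, let $\gamma(E)$ be the gluing isomorphism from the tensor product of the lines of the pieces to $o(Q_t^+)$. Put $\theta_t=\gamma(c_t)^{-1}\gamma(d)$, where $d$ consists of all the $d_e$.

Given a nest $n$, let $d'$ consist of the $d_e$ with $e$ not internal to $n$. By associativity of gluing, the three maps in the statement are
$$\gamma(c_n,d')^{-1}\gamma(d),\qquad\gamma(c_n,c_t)^{-1}\gamma(c_n,d'),\qquad\gamma(c_t)^{-1}\gamma(c_n,c_t).$$
Their composite is $\theta_t$. ∎

## 5. Moduli spaces and categories of cobordisms

### 5.1. The operations

Put $C(\tau)=\ell(\tau)\otimes CI(N_\tau)$, and let $H(\tau)$ be its homology. Lemmas 4.2 and 4.3 give maps
$$m_t\colon\bigotimes_vC(\tau(v))\to C(\tau(t)).$$
Let $m_t=\partial$ when $t$ has one vertex. By (I1) and the description of the facets of $K_t$, these maps satisfy the homotopy operad relations
$$\sum_n\pm\, m_{t/n}\circ m_n=0,\tag{5.1}$$
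where $n$ runs over all non-empty connected sets of vertices of $t$.

Trees with two vertices give associative products on homology. We write $x\cdot y$ for the result of grafting $y$ onto a leaf of $x$. Up to sign, this product is the cobordism map of $W(Q_t)$.

Given an isomorphism $Z\cong Y_1\cdots Y_n$, the disc with $n$ parallel seams $Y_1,\dots,Y_n$ has a relative invariant
$$u\in H(Z;Y_1,\dots,Y_n).$$

**Lemma 5.1.** *The map $x\mapsto x\cdot u$ is an isomorphism*
$$H(Z';\dots,Z,\dots)\to H(Z';\dots,Y_1,\dots,Y_n,\dots).$$
*Each $Y$ has a class $e_Y\in H(Y;Y)$ that acts as the identity at every leaf or root labelled $Y$.*

*Proof.* Filling the upper hole with the disc defining $u$ produces a cylinder. This proves the first assertion.

Take $n=1$ and $Z=Y_1=Y$. Then $y\mapsto u\cdot y$ is also given by a cylinder. Choose $e,e'$ with $u\cdot e=u=e'\cdot u$. Any class with a leaf labelled $Y$ has the form $x\cdot u$, so $e$ acts on it as the identity. In the same way $e'$ acts as the identity at roots. Finally $e'=e'\cdot e=e$. ∎

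We use three special cases of (5.1).

- Linear trees define an $A_\infty$-category $\mathcal A(\Sigma,\Sigma')$. Its objects are the cobordisms $\Sigma\to\Sigma'$, and $\hom(Z,Y)=C(Z;Y)$. Let $\mathcal D(\Sigma,\Sigma')$ be its split-closed derived category.
- Trees with exactly one non-unary vertex make $C(Z;Y_1,\dots,Y_n)$ a module in its $n+1$ variables, contravariant in $Z$ and covariant in the $Y_i$.
- Trees with exactly two non-unary vertices, both binary, define module morphisms
$$C(Z;-,Y_3)\otimes_{\mathcal A}C(-;Y_1,Y_2)\ \to\ C(Z;Y_1,Y_2,Y_3)\ \leftarrow\ C(Z;Y_1,-)\otimes_{\mathcal A}C(-;Y_2,Y_3).\tag{5.2}$$

In the last case, the unary vertices between the two binary ones carry the entries of the bar complex. The terms of (5.1) in which $n$ contains both binary vertices involve the module structure of the target. The other terms involve that of the tensor product. All these structures are cohomologically unital by Lemma 5.1.

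### 5.2. Concatenation

By Lemma 5.1, the Yoneda morphism of $u$ is a quasi-isomorphism
$$C(-;Y_1\cdots Y_n)\simeq C(-;Y_1,\dots,Y_n).\tag{5.3}$$
For the same reason, isomorphic cobordisms are isomorphic objects. For fixed $Y'$, the $A_\infty$-functor $Y\mapsto C(-;Y,Y')$ induces an exact functor between the categories $\mathcal D$, and by (5.3) it sends $Y$ to $YY'$. The same holds for concatenation on the left.

**Proposition 5.2.** *Both maps in (5.2) are quasi-isomorphisms. Concatenation with $1_\Sigma$ is an equivalence.*

*Proof.* Represent $u$ by a cocycle. By (5.3) and the Yoneda lemma, $x\mapsto x\otimes u$ is a quasi-isomorphism from $C(Z;Y_1Y_2,Y_3)$ to the left-hand tensor product. Its composite with the left-hand map induces $x\mapsto x\cdot u$, which is an isomorphism. The right-hand map is treated in the same way.

The functor $Y\mapsto Y1_\Sigma$ preserves the isomorphism class of every cobordism. On morphisms it is the map $H(Y;Y')\to H(Y;Y',1_\Sigma)$, $x\mapsto u\cdot x$, where $u\in H(Y;Y,1_\Sigma)$. This is given by a cylinder. ∎

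### 5.3. Eigenvalues

The surfaces labelling the patches of a quilt are all homologous in $W(Q)$. So each $H(\tau)$ has well-defined projections $\pi_\lambda$ onto the generalized eigenspaces of (I3). By (I2),
$$\pi_\lambda(x\cdot y)=\pi_\lambda x\cdot y=x\cdot\pi_\lambda y.$$
Thus the $\pi_\lambda e_Y$ are orthogonal idempotents with sum $e_Y$, and $\pi_\lambda e_Y$ acts as $\pi_\lambda$ at any leaf or root.

These idempotents split $Y=\bigoplus_\lambda Y_\lambda$, and split $\mathcal D(\Sigma,\Sigma')$ into finitely many orthogonal blocks $\mathcal D_\lambda(\Sigma,\Sigma')$. All the modules above are block diagonal, and concatenation preserves blocks. The block $\mathcal D_\lambda(\Sigma,\Sigma')$ is zero unless both genera are at least $k(\lambda)$.

## 6. Resolution of the identity cobordism

### 6.1. Surgery triangles

**Proposition 6.1.** *Let $Y_0,Y_1,Y_2\colon\Sigma\to\Sigma'$ be related as in (I5), by surgeries on a knot in the interior. Then $\mathcal D(\Sigma,\Sigma')$ contains an exact triangle $Y_0\to Y_1\to Y_2\to Y_0[1]$.*

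*Proof.* We extend $f_0$, $f_1$ and $h$ to maps of modules.

Take a linear tree and place one or two *dots* on its top edge. At a dot, the label changes from $Y_i$ to $Y_j$, and we insert $X_{ij}$ in place of a segment of (seam)$\,\times Y_i$. This makes sense because $X_{ij}$ is a product near $\Sigma$ and $\Sigma'$. Counting the dots as vertices gives a linear tree $t$ and an associahedron $K_t$.

We construct families over $K_t$ by the induction of Lemma 4.2. First treat a single dot carrying $X_{01}$, $X_{12}$ or $X_{02}$. In the last case, keep the metric broken along $\partial U$, with no perturbation on $U$.

Next treat two dots carrying $X_{01}$ and $X_{12}$. Over the facet of a nest containing a true vertex, break along the surrounding circle and use the product family. The only other nest consists of the two dots. Over its facet, use the family for a single dot carrying $X_{02}$. The underlying dotted quilts extend over $K_t$ by $(*)$, since the space of positions of the dots is contractible. The metrics on the 4-manifolds extend by convexity. When there is only one true vertex, we use the families of (I5).

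Topologically, a dot is a vertex of type $(Y_i;Y_{i+1})$ whose incoming boundary has been filled by $X_{i,i+1}$. So Lemma 4.3 orients all these families, once we choose a generator of one fixed line for each of $X_{01}$ and $X_{12}$. The parities of these two lines only shift the terms of the triangle.

The facet of the two dots meets no compactified moduli space of dimension at most one. Indeed, an instanton on $U$ has charge $\kappa\ge\frac14$, because the bundle is non-trivial. Its index is therefore $8\kappa-3\geq-1$. Gluing along $S^3$ adds 3, and the facet has codimension one. So the other component of a broken solution would lie in a parametrized moduli space of dimension at most $1-2-1<0$, which is empty.

By (I1), single dots now define module morphisms $F_i\colon C(-;Y_i)\to C(-;Y_{i+1})$, and two dots define a null-homotopy $\mathcal H$ of $F_1F_0$. Hence
$$(F_0,\mathcal H)\colon C(-;Y_0)\to\operatorname{Cone}(F_1)$$
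is a module morphism. Its linear term at an object $Z$ is the map $(f_0,h)$ for the closed manifolds $[Y_iZ^t]$. This is a quasi-isomorphism by (I5). ∎

### 6.2. Lowering the genus

Fix $\lambda$. **Until Section 7.2, all objects, morphism groups and modules are replaced by their $\lambda$-parts.** Morphism groups include both parities.

**Lemma 6.2.** *Every element of $\operatorname{End}(1_\Sigma)$ is invertible or nilpotent.*

*Proof.* This ring is $V=I(\Sigma\times S^1)_\lambda$ with the pair-of-pants product. Consider the algebra of operators on $V$ generated by $\mu(H_*(\Sigma))$. Let $\mathfrak m$ be its ideal generated by
$$\mu(\Sigma)-\lambda_1,\qquad\mu(\mathrm{pt})-\lambda_2,\qquad\mu(H_1(\Sigma)).$$
These operators are nilpotent and graded-commute, so $\mathfrak m$ is nilpotent. By (I2) they pass through the product up to sign. Hence $\mathfrak mV$ is a two-sided ideal, and $(\mathfrak mV)^r\subset\mathfrak m^rV$ vanishes for large $r$. By (I3), $V/\mathfrak mV$ has dimension at most one. ∎

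**Proposition 6.3.** *Suppose $\Sigma$ has genus $g>k(\lambda)$. Then $1_\Sigma\in\langle D_1,\dots,D_N\rangle$ for finitely many cobordisms $D_j$, each of which factors through a surface of genus $g-1$.*

*Proof.* Fix $p\in\Sigma$ and a chain of $2g$ non-separating curves avoiding $p$. Let $\gamma_1,\dots,\gamma_N$ run through this chain $4g+2$ times. By the chain relation [FM, Prop. 4.12], the product of the corresponding Dehn twists is isotopic to the identity relative to $p$. This holds for twists of either handedness.

Place the $\gamma_j$ at increasing heights in $\Sigma\times[0,1]$, with the surface framing. Let $Y_j$ be the result of $(-1)$-surgery on $\gamma_1,\dots,\gamma_j$, with bundle dual to the arc $\omega=\{p\}\times[0,1]$. It is the mapping cylinder of the product of the first $j$ twists. Thus $Y_0=1_\Sigma$. Since the relation holds relative to $p$, also $Y_N\cong1_\Sigma$, bundles included.

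Let $D_j$ be the $0$-surgery on $\gamma_j\subset Y_{j-1}$, with the bundle of (I5). It contains the surface obtained by compressing $\Sigma$ along $\gamma_j$. This surface has genus $g-1\geq1$ and separates the two ends, so its bundle is non-trivial. Thus $D_j$ factors as required.

Proposition 6.1 gives morphisms $a_j\colon Y_{j-1}\to Y_j$ with cones $D_j$. Let $z\in\operatorname{End}(1_\Sigma)$ be their composite. By the octahedral axiom, the cone of every power of $z$ lies in $\langle D_1,\dots,D_N\rangle$. If $z^r=0$, this cone is a sum of two shifts of $1_\Sigma$, and the proposition follows. By Lemma 6.2, it remains to show that $z$ is not invertible.

Suppose it is. Then $a_1$ is split injective, so $Y_1\cong1_\Sigma\oplus D_1$. The double $[Y_1Y_1^t]$ of a mapping cylinder is $\Sigma\times S^1$ with the product bundle. So $\operatorname{End}(Y_1)$ and $\operatorname{End}(1_\Sigma)$ have the same finite dimension. This forces $D_1=0$ in $\mathcal D_\lambda$.

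As a manifold, $D_1$ consists of a 2-handle attached along $\gamma_1$, followed by the same cobordism reversed. Let $E\colon\Sigma\to\Sigma''$ be given by a 2-handle along a curve meeting $\gamma_1$ once, with any extension of the bundle. In $E^tD_1E$ the four handles cancel in pairs. So $E^tD_1E$ is a mapping cylinder of genus $g-1$, and
$$\operatorname{End}(E^tD_1E)\cong I(\Sigma''\times S^1)_\lambda.$$
This group is non-zero by (I3), because $g-1\geq k(\lambda)$. But concatenation is an exact functor, so it sends the zero object $D_1$ to zero. This is a contradiction. ∎

Fix a surface $S=S_\lambda$ of genus $k(\lambda)$.

**Theorem 6.4.** *For every $\Sigma$ there are finitely many cobordisms $P_j\colon\Sigma\to S$ and $R_j\colon S\to\Sigma$ such that $1_\Sigma\in\langle P_jR_j\rangle$.*

*Proof.* We induct on the genus $g$. If $g<k(\lambda)$, then $1_\Sigma=0$. If $g=k(\lambda)$, take mutually inverse mapping cylinders.

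If $g>k(\lambda)$, write each cobordism of Proposition 6.3 as $D=E\,1_{\Sigma''}E'$, with $\Sigma''$ of genus $g-1$. By induction, $1_{\Sigma''}\in\langle P_i''R_i''\rangle$. Since concatenation is exact, $D\in\langle(EP_i'')(R_i''E')\rangle$. ∎

## 7. Construction of the field theory

### 7.1. The bimodules

For $Y\colon\Sigma\to\Sigma'$, define a bimodule over $\mathcal A(S,\Sigma')$ and $\mathcal A(S,\Sigma)$ by
$$\mathcal M(Y)(T',T)=C(T';T,Y).$$
The module structure in the variable $Y$ makes $\mathcal M$ an $A_\infty$-functor. It induces an exact functor from $\mathcal D_\lambda(\Sigma,\Sigma')$ to the derived category of bimodules over the $\lambda$-blocks.

**Proposition 7.1.** *One has $\mathcal M(YY')\simeq\mathcal M(Y')\otimes\mathcal M(Y)$, and $\mathcal M(1_\Sigma)$ is the diagonal bimodule.*

*Proof.* Proposition 5.2 and (5.3) give quasi-isomorphisms of bimodules in $(T'',T)$:
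$$\begin{aligned}C(T'';-,Y')\otimes_{\mathcal A}C(-;T,Y)&\simeq C(T'';T,Y,Y')\\&\simeq C(T'';T,-)\otimes_{\mathcal A}C(-;Y,Y')\\&\simeq C(T'';T,YY').\end{aligned}$$
This is the first assertion. The bimodule $\mathcal M(1_\Sigma)$ represents concatenation with $1_\Sigma$, so it is invertible by Proposition 5.2. It is also isomorphic to its own square. Hence it is the diagonal. ∎

**Lemma 7.2.** *Let $P\colon\Sigma\to S$ and $R\colon S\to\Sigma'$.*

1. *$\mathcal M(PR)$ is the free bimodule $\hom(-,R)\otimes\hom(P^t,-)$.*
2. *For every $Y\colon\Sigma\to\Sigma'$, the map $\operatorname{Hom}(PR,Y)\to\operatorname{Ext}^*(\mathcal M(PR),\mathcal M(Y))$ is bijective.*

*Proof.* The type $(R;P^t,PR)$ has closed manifold $[P^tPRR^t]$. Consider the disc with two seams, one joining $P^t$ to $P$ and the other joining $R$ to $R^t$. Its three patches are labelled $\Sigma$, $S$ and $\Sigma'$. Let
$$\eta\in H(R;P^t,PR)=H^*\mathcal M(PR)(R,P^t)$$
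be its relative invariant.

By the Yoneda lemma, $\eta$ defines a morphism from the free bimodule to $\mathcal M(PR)$. On homology, this morphism is
$$H(T';R)\otimes H(P^t;T)\to H(T';T,PR),\qquad a\otimes b\mapsto\pm\, a\cdot\eta\cdot b.$$
Its quilt is a pair of pants, with inputs $[RT'^t]$ and $[TP]$ and output $[TPRT'^t]$. Each of its four seams runs from an input to the output. The patches labelled $\Sigma$ and $\Sigma'$ are strips. The patch labelled $S$ is an octagon, meeting each input once and the output twice.

The 4-manifold is therefore the excision cobordism for the two cobordisms $TP$ and $RT'^t$ from $S$ to $S$. It induces an isomorphism by (I4). This proves item 1.

By item 1, evaluation on $\eta$ identifies $\operatorname{Ext}^*(\mathcal M(PR),\mathcal M(Y))$ with $H(R;P^t,Y)$. The map in item 2 becomes
$$H(PR;Y)\to H(R;P^t,Y),\qquad x\mapsto\pm\,\eta\cdot x.$$
Its quilt is a cylinder from $[YR^tP^t]$ to $[P^tYR^t]$, so it is bijective. ∎

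**Theorem 7.3.** *The functor $\mathcal M$ is an equivalence from $\mathcal D_\lambda(\Sigma,\Sigma')$ to the category of perfect bimodules. The finitely many cobordisms $R_j$ of Theorem 6.4 split-generate $\mathcal D_\lambda(S,\Sigma)$.*

*Proof.* Let $Z\colon\Sigma\to\Sigma'$. Concatenating the conclusion of Theorem 6.4 with $Z$ gives $Z\in\langle P_j(R_jZ)\rangle$. So the cobordisms factoring through $S$ split-generate $\mathcal D_\lambda(\Sigma,\Sigma')$.

By Lemma 7.2(2) and the five lemma, $\mathcal M$ is fully faithful. Its image is thick, because its source is split-closed. By Lemma 7.2(1), the image is generated by free bimodules and contains all of them. This proves the first assertion.

Now let $T\colon S\to\Sigma$. Theorem 6.4 gives $T\in\langle TP_jR_j\rangle$. By (5.3) and Lemma 7.2(1),
$$\hom(-,TP_jR_j)\simeq\mathcal M(P_jR_j)(-,T)\simeq\hom(-,R_j)\otimes\hom(P_j^t,T).$$
So $TP_jR_j$ is a finite sum of shifts of $R_j$. ∎

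### 7.2. Proof of Theorem A

Let $G_\lambda(\Sigma)=\bigoplus_j(R_j)_\lambda$. By Theorem 7.3, it split-generates $\mathcal D_\lambda(S_\lambda,\Sigma)$. Let $A_\lambda(\Sigma)$ be a minimal model of its endomorphism algebra. Let $M_\lambda(Y)$ be a minimal model of the restriction of $\mathcal M(Y)$ to these generators. As vector spaces,
$$A_\lambda(\Sigma)=\bigoplus_{i,j}I([R_iR_j^t])_\lambda,\qquad M_\lambda(Y)=\bigoplus_{i,j}I([R_i\,Y\,R_j'^t])_\lambda,\tag{7.1}$$
where the $R_j'$ are the generators for $\Sigma'$. Both are finite-dimensional, and vanish for all but finitely many $\lambda$. Set $A=\prod_\lambda A_\lambda$ and $M=\bigoplus_\lambda M_\lambda$.

Restriction to split-generators preserves tensor products, Ext groups and perfect objects. So item 1 is Proposition 7.1, and item 4 follows from Theorem 7.3. The same theorem gives
$$I([YZ^t])_\lambda\cong\operatorname{Ext}^*(M_\lambda(Z),M_\lambda(Y)),$$
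compatibly with composition. Summing over $\lambda$ gives item 2. Finally, the diagonal bimodule is $M(1_\Sigma)$, which is perfect. This is item 3. ∎

### 7.3. Proof of the Corollaries

*Proof of Corollary A.* Take $Z=1_\Sigma$ in Theorem A(2), and use $M(1_\Sigma)\simeq A(\Sigma)$. For $Y=1_\Sigma$, composition in $H(1_\Sigma;1_\Sigma)$ is induced by (pair of pants)$\,\times\Sigma$. ∎

*Proof of Corollary B.* Take $\lambda=(0,2)$, so that $S_\lambda=T^2$. Put $\Sigma=F\#T^2$ and $A^\#(F)=A_\lambda(\Sigma)$.

If $\partial N=F$, let $T_N$ be the boundary connected sum of $N$ with $T^2\times[0,1]$, with bundle dual to a vertical arc in the second summand. This is a cobordism $T^2\to\Sigma$. Let $M^\#(N)$ be a minimal model of $\hom(G_\lambda(\Sigma),T_N)$. Since $G_\lambda(\Sigma)$ split-generates,
$$\operatorname{Ext}^*(M^\#(N_0),M^\#(N_1))\cong I([T_{N_1}T_{N_0}^t])_\lambda=I\big((-N_0\cup_FN_1)\#T^3\big)_\lambda.$$
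The instanton homology of this connected sum consists of two copies of $I^\#$ [Sc, §1]. Its eigenvalues lie in $\Lambda_1=\{(0,\pm2)\}$, and $\rho$ exchanges the two generalized eigenspaces. So each of them is isomorphic to $I^\#$. ∎

*Proof of Corollary C.* Let the $Z_i$ be the cobordisms $R_b'^tR_a$ appearing in (7.1), for all $\lambda$.

A cobordism with corners defines a class $x\in H(Y;Y')$. The hypothesis of item 1 implies that $M(x)$ is a quasi-isomorphism. So $x$ is invertible, by Theorem A(2). Composition with $x$ is then an isomorphism $H(Z^t;Y)\to H(Z^t;Y')$ for every $Z$, which is the conclusion.

By smoothness, the diagonal bimodules of $A(\Sigma)$ and $A(\Sigma')$ are summands of iterated cones of finitely many free bimodules, say $c_1$ and $c_2$ of them. Corollary A and Theorem A(1) give
$$\dim I([Y'Y^t])\le c_1\dim H^*\big(M(Y^t)\otimes_{A(\Sigma')}M(Y')\big)\le c_1c_2\dim M(Y^t)\dim M(Y').$$
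Reversing orientation does not change the dimension of instanton homology. So (7.1) bounds the last two factors by $r(Y)$ and $r(Y')$. ∎

## 8. Relation with symplectic Floer theory

In [C, §8], the field theory in dimensions 2 to 4 appears as a composite
$$\mathcal Cob_{2..4}\to\mathcal Symp\to A_\infty\text{-}\mathcal Cat.$$
Theorem A gives a gauge-theoretic counterpart of this composite. The tree operations of Section 5 supply higher homotopies for the gluing isomorphisms, but we have not packaged them as an $(\infty,2)$-functor.

We expect $A(\Sigma)$ to be Morita equivalent to two copies of the Fukaya category of the moduli space of flat connections on $\Sigma$. The doubling is the one described after (I3). This categorical form of the Atiyah–Floer conjecture is not proved here.

Complex coefficients enter through (I2)–(I4). The non-trivial bundle keeps every closed 3-manifold in the construction admissible. Surfaces cut along circles can be reglued to carry the trivial bundle, so an extension to dimension one must confront reducible connections. This is where the group actions studied in [C] should be needed.
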